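\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,fullpage,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{assu}{Assumption}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Local limit theorems for random walks on self-similar graphs without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quenched local limit theorem is proved for random walks among uniformly elliptic, mixing conductances on an arbitrary self-similar graph of finite type that satisfies a parabolic Harnack inequality. No symmetry, finite ramification or uniqueness theorem is used, and no subsequence is taken: there is a deterministic diffusion whose transition density is asymptotic to that of the walk at all large times. The Harnack inequality is shown to be equivalent to tightness, so that on these graphs tightness alone forces homogenisation. The main step is to prove that the locally invariant energy forms make up a finite-dimensional space, on which rescaling generates a relatively compact group. When the spectral dimension is less than two this group is finite, which gives an invariance principle with a self-similar limit.
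\end{abstract}

\section{Introduction}

At large times, the transition probabilities of a random walk among independent, identically distributed, uniformly elliptic conductances on the integer lattice are described by a deterministic Gaussian kernel (see \cite{BH}). Croydon and Hambly \cite{CH} showed that, for a general sequence of graphs, such a local limit theorem follows from two inputs: tightness of the transition densities, and weak convergence of the walks. On fractal graphs the first is often available when the second is not. The standard constructions of diffusions on infinitely ramified fractals, such as \cite{KZ}, proceed by compactness, and the theorem obtained in \cite{CH} for Sierpinski carpets holds only along subsequences. In this article we prove that, for self-similar graphs of finite type, tightness is the only input needed.

We first fix the setting. Let $(F,d)$ be an unbounded geodesic metric space whose closed balls are compact, and write $B(x,r)$ for an open ball. Let $\delta:F\to F$ be a bijection with $d(\delta x,\delta y)=Ld(x,y)$ for some $L>1$, and let $o$ be its fixed point. Let $\cG$ be a connected graph with vertex set $V\subset F$ and graph distance $d_\cG$, and let $G^n:=\delta^{-n}\cG$, with vertex set $V^n$. A \emph{chart} is an isometry $\psi$ from a ball $B(x,r)$ onto the ball $B(\psi(x),r)$ which, for all $n$ at least some $n(\psi)$, restricts to an isomorphism between the subgraphs of $G^n$ induced on the two balls.

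\begin{assu}\label{geom}
(a) Every point of $F$ is within a bounded distance of $V$, and $d_\cG\asymp d$ on $V$.

(b) For some $\alpha\geq1$, we have $\#(V\cap B(x,r))\asymp r^\alpha$ for $x\in V$, $r\geq1$.

(c) There exist $r_0>0$, an integer $n_0$ and a bounded set $K\subset F$ such that every ball of radius $r_0$ is mapped onto a ball with centre in $K$ by a chart with $n(\psi)\leq n_0$.
\end{assu}

Part (c) is what we mean by finite type. It holds when $F$ is made of copies of a self-similar set that meet in finitely many ways. It does not ask for any reflection or rotation of that set.

Given positive edge weights $\mu=(\mu_{xy})$, let $X$ be the walk on $\cG$ that jumps at rate one to a neighbour chosen with probability proportional to the weight. Let $p_t(x,y)$ be its transition density with respect to the measure $\nu^0(\{x\}):=\sum_y\mu_{xy}$. Our analytic assumption concerns the unweighted graph only. It is equivalent to the parabolic Harnack inequality with exponent $\beta$.

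\begin{assu}\label{hk}
There exists $\beta\geq2$ such that, when $\mu\equiv1$,
\begin{equation}\label{HK}
\frac{c_1}{t^{\alpha/\beta}}\exp\Big(-c_2\Big(\frac{d(x,y)^\beta}{t}\Big)^{\frac1{\beta-1}}\Big)\leq p_t(x,y)\leq
\frac{c_3}{t^{\alpha/\beta}}\exp\Big(-c_4\Big(\frac{d(x,y)^\beta}{t}\Big)^{\frac1{\beta-1}}\Big)
\end{equation}
for all $x,y\in V$ and $t\geq 1\vee d_\cG(x,y)$.
\end{assu}

We transport the weights to $G^n$, and set
\[X^n_t:=\delta^{-n}X_{L^{\beta n}t},\qquad \nu^n:=L^{-\alpha n}\nu^0(\delta^n\,\cdot\,),\qquad p^n_t(x,y):=L^{\alpha n}p_{L^{\beta n}t}(\delta^nx,\delta^ny).\]
Now let the weights be random, with law $\PP$. A chart is \emph{admissible} if, for all $n\geq n(\psi)$, the isomorphism it induces also preserves the joint law of the weights. Let $m(r)$ be the supremum of $|\PP(A\cap A')-\PP(A)\PP(A')|$ over events $A,A'$ determined by two sets of edges of $\cG$ at distance at least $r$.

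\begin{assu}\label{wts}
(a) The weights lie in a fixed compact subinterval of $(0,\infty)$.

(b) The charts in Assumption \ref{geom}(c) can be chosen to be admissible.

(c) $\int_1^\infty m(r)r^{-1}dr<\infty$.

(d) The mean measures $\EE\nu^n$ converge vaguely to a measure $\nu$ on $F$.
\end{assu}

Deterministic weights are allowed. For independent, identically distributed weights, (b) and (c) are automatic and (d) is a matter of counting edges. Our main result is the following.

\begin{thm}\label{main}
Suppose Assumptions \ref{geom}, \ref{hk} and \ref{wts} hold. There exists a deterministic, conservative, $\nu$-symmetric diffusion $\bar X$ on $F$, with a jointly continuous transition density $\bar p$ satisfying bounds of the form (\ref{HK}) for all $t>0$, such that, $\PP$-a.s., for every $R>0$,
\[\lim_{t\to\infty}\ t^{\alpha/\beta}\sup_{x\in V\cap B(o,Rt^{1/\beta})}\ \sup_{y\in V}\,\big|p_t(x,y)-\bar p_t(x,y)\big|=0.\]
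\end{thm}

Whether the sequence $(X^n)$ itself converges is thus a question about the scaling of the single process $\bar X$. Let $\bar\cE$ be its Dirichlet form. Put $\rho:=L^{\beta-\alpha}$, and define the rescaling of a quadratic form by $(\sigma\cE)(f):=\rho\,\cE(f\circ\delta^{-1})$.

\begin{thm}\label{scal}
Suppose Assumptions \ref{geom}, \ref{hk} and \ref{wts} hold.

(a) The forms $\sigma^n\bar\cE$, $n\in\mathbb Z$, span a finite-dimensional space, on which $\sigma$ generates a relatively compact group. Moreover, $\PP$-a.s., if $n_k\to\infty$, $\sigma^{n_k}\bar\cE\to\cE'$ and $V^{n_k}\ni x_k\to x$, then $X^{n_k}$ started from $x_k$ converges in distribution in $D(\mathbb R_+,F)$ to the diffusion associated with $\cE'$ started from $x$, and the transition densities converge locally uniformly.

(b) If the spectral dimension $2\alpha/\beta$ is less than two, then $\sigma^\ell\bar\cE=\bar\cE$ for some $\ell\geq1$. Hence $\bar X$ is self-similar, and the convergence in (a) holds along each residue class modulo $\ell$.
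\end{thm}

Part (b) fails when $2\alpha/\beta=2$, and $\ell$ cannot always be taken to be one; see Section \ref{sharp}. Our last result shows that Assumption \ref{hk} is no stronger than the tightness needed for a subsequential theorem. We write $\tau_B$ for the exit time from $B$ and $\mathbf P^n_x$ for the law of $X^n$.

\begin{thm}\label{tight}
Suppose Assumption \ref{geom} holds, $\mu\equiv1$ and $\beta\geq2$. Then Assumption \ref{hk} holds if and only if, for all $R,r>0$ and compact intervals $I\subset(0,\infty)$,
\begin{equation}\label{T1}
\lim_{s\to0}\limsup_{n\to\infty}\sup_{x\in V^n\cap B(o,R)}\mathbf P^n_x(\tau_{B(x,r)}\leq s)=0,
\end{equation}
\begin{equation}\label{T2}
\lim_{s\to0}\limsup_{n\to\infty}\sup_{\substack{x,y,z\in V^n\cap B(o,R):\\ d(y,z)\leq s}}\ \sup_{t\in I}|p^n_t(x,y)-p^n_t(x,z)|=0.
\end{equation}
\end{thm}

Earlier homogenisation theorems on fractals rest on one of two special structures. For finitely ramified sets, the problem reduces to iterating a map on a finite network; see \cite{Koz}, \cite{KK}, \cite{HM}, \cite{Pei} and, most recently, \cite{CJQ}. Among these, Peirone's deterministic theorem \cite{Pei} is the closest in spirit to ours, since it assumes neither symmetry nor uniqueness. For generalised Sierpinski carpets, the reflections of the cube lead to the uniqueness theorem of \cite{BBKT}. Using it, Cao and Chen proved convergence of the deterministic approximations \cite{CC1}, and very recently a quenched invariance principle for diffusions on pre-carpets with uniformly elliptic, polynomially mixing coefficients whose law is invariant under the local isometries of the carpet \cite{CC2}. See also \cite{CCQ} for anisotropic diffusions on the standard planar carpet. These papers identify the limit as Brownian motion on the carpet, which we do not attempt. Our theorems instead cover both classes at once, together with infinitely ramified graphs and laws for which no uniqueness theorem is available. The mixing rate may also be as slow as $(\log r)^{-2}$.

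The proof has three steps. In Section \ref{sub} we find one deterministic subsequential limit $\cE$. The argument that it is deterministic follows an idea of \cite{DM}, which is also used in \cite{CC2}. In Section \ref{inv} we show that the forms invariant under charts make up a finite-dimensional space. This takes the place of uniqueness. It comes from the compactness of harmonic functions, as do the dimension bounds of \cite{Che}, \cite{Hino} and \cite{Kl}. In Section \ref{proof} we show that if $G^n$ is close to $\cE$, then $G^{n+j}$ is close to $\sigma^j\cE$, with an error that does not grow with $j$. This step is a form of the method of oscillating test functions \cite{MT}. It uses overlapping balls rather than cells, and so needs no trace theorem and no information about energy on cell boundaries. Theorem \ref{tight} is proved in Section \ref{conv}, and Section \ref{ex} contains examples.

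\section{Subsequential limits}\label{sub}

Assumptions \ref{geom}, \ref{hk} and \ref{wts} are in force until the end of Section \ref{proof}. Multiplying $d$ by a constant, we take $r_0=10$. The level $n$ is always assumed to exceed a fixed constant. Constants $c,C$ never depend on the weights or on the parameters $n,j,w,\eps$ appearing below. The assumptions give $\nu(B(x,r))\asymp r^\alpha$ and $\nu(\delta\,\cdot\,)=L^\alpha\nu$.

For functions on $V^n$, define
\[\Gamma^n(u,v)(\{x\}):=\tfrac12\rho^n\sum_y\mu_{xy}(u(x)-u(y))(v(x)-v(y)),\qquad \cE^n(u,v):=\Gamma^n(u,v)(F).\]
We abbreviate $\Gamma^n(u,u)$ to $\Gamma^n(u)$, and similarly for other bilinear maps. Then $\cE^n$ is the Dirichlet form of $X^n$ on $L^2(\nu^n)$. Let $A^n\geq0$ be the associated operator and $P^n_t:=e^{-tA^n}$.

Under Assumption \ref{geom}(b), the bounds (\ref{HK}) are equivalent to the parabolic Harnack inequality \cite{GT}, which is stable under bounded changes of the weights \cite{BBst}. They therefore hold for all our weights, with the same constants. We use the following standard consequences (see also \cite{Bar}). For some $\eta\in(0,1)$,
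\begin{equation}\label{exit}
\mathbf P^n_x(\tau_{B(x,r)}\leq t)\leq Ce^{-cr/t^{1/\beta}},\qquad t\geq L^{-\beta n},
\end{equation}
\begin{equation}\label{hol}
|P^n_tf(x)-P^n_tf(y)|\leq C\big(d(x,y)/t^{1/\beta}\big)^\eta\|f\|_\infty,\qquad t>0,
\end{equation}
\begin{equation}\label{reg}
|f(x)-f(y)|^2\leq Cd(x,y)^{2\eta}\Big(\Gamma^n(f)(B(w,9))+\sup_{B(w,9)}|A^nf|^2\Big),\qquad x,y\in B(w,5).
\end{equation}
The last of these combines the Poincar\'e inequality, the H\"older estimate for harmonic functions and the bound on mean exit times.

Let $\fE$ be the set of conservative Dirichlet forms on $L^2(F,\nu)$ with a jointly continuous heat kernel that satisfies (\ref{HK}) and (\ref{hol}) for all $t>0$, with the constants just fixed. The heat kernel of $\sigma^n\cE$ is obtained from that of $\cE$ by the same rescaling that gives $p^n$ from $p$, so $\sigma\fE=\fE$. Each $\cE\in\fE$ is regular and strongly local, and satisfies the Poincar\'e inequality and the capacity and mean exit time bounds with exponent $\beta$. It also satisfies the analogues of (\ref{exit}) and (\ref{reg}), the latter also for functions that are harmonic in $B(w,9)$, with uniform constants (see \cite{BBK}, \cite{BGK}). By \cite{GHL},
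\[\cE(f)\asymp\sup_{r>0}r^{-\alpha-\beta}\iint_{d(x,y)<r}(f(x)-f(y))^2\nu(dx)\nu(dy).\]
Thus all forms in $\fE$ have the same domain $\cF$ and are uniformly comparable. By the domination principle \cite{Mos}, so are their energy measures. We set $\cD:=\cF\cap C_c(F)$, and normalise the energy measure $\Gamma$ of $\cE$ by
\begin{equation}\label{em}
2\int\chi\,d\Gamma(u,v)=\cE(u,\chi v)+\cE(v,\chi u)-\cE(\chi,uv),\qquad u,v,\chi\in\cD.
\end{equation}
The same identity holds for $\Gamma^n$ and $\cE^n$.

We compare graphs and forms by means of the following quantities. For $\lambda>0$ and $\varphi\in C_c(F)$, let
\[Q^n(\lambda,\varphi):=\min_u\big\{\cE^n(u)+\lambda\|u-\varphi\|^2_{L^2(\nu^n)}\big\}
=\lambda\langle\varphi,\varphi\rangle-\lambda^2\int_0^\infty e^{-\lambda t}\langle P^n_t\varphi,\varphi\rangle dt,\]
and define $Q_\cE(\lambda,\varphi)$ in the same way. As $\lambda\to\infty$, $Q_\cE(\lambda,\varphi)$ increases to $\cE(\varphi)\in[0,\infty]$. Fix a countable subset $\mathcal S$ of $C_c(F)$ that is dense in $L^2(\nu)$. The values $Q_\cE(1,\varphi)$, $\varphi\in\mathcal S$, determine the resolvent, and hence $\cE$. We write $G^n\to\cE$ if $\nu^n\to\nu$ vaguely and the difference between $p^n$ and the heat kernel of $\cE$ tends to zero at the vertices, uniformly on compact subsets of $(0,\infty)\times F^2$.

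\begin{lem}\label{cpt}
(a) If each $G^n$ carries weights with law $\PP$, coupled in any way for different $n$, then $\nu^n\to\nu$ almost surely.

(b) If the weights, which may depend on $n$, are such that $\nu^n\to\nu$ along some sequence, then $G^n\to\cE$ along a subsequence, for some $\cE\in\fE$. Similarly, $\fE$ is sequentially compact for locally uniform convergence of heat kernels. In both cases, $Q(\lambda,\varphi)$ converges to $Q_\cE(\lambda,\varphi)$ for all $\lambda,\varphi$.
\end{lem}
\begin{proof}
For $\varphi\in C_c(F)$, the integral $\int\varphi\,d\nu^n$ is a sum of $O(L^{\alpha n})$ terms of size $O(L^{-\alpha n})$, each depending on one edge. Splitting pairs of edges of $\cG$ at distance $L^{n/2}$ bounds its variance by $C(L^{-\alpha n/2}+m(L^{n/2}))$. This is summable, and (a) follows from the Borel--Cantelli lemma.

The kernels are bounded by (\ref{HK}), equicontinuous in space by (\ref{hol}), and equicontinuous in time because $|\partial_tp^n_t|\leq Ct^{-1}\sup p^n_{t/2}$. So they have locally uniform subsequential limits. By (\ref{exit}) no mass escapes to infinity, and therefore conservativeness and the Chapman--Kolmogorov equation pass to the limit, as do (\ref{HK}) and (\ref{hol}). The last claim follows by dominated convergence.
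\end{proof}

For $f\in C_c(F)$, write $u_n\to f$ if the functions $u_n$ on $V^n$ are supported in a fixed compact set and $\sup_{V^n}|u_n-f|\to0$. Call $(u_n)$ a \emph{recovery sequence} for $f\in\cD$ if, in addition, $\cE^n(u_n)\to\cE(f)$.

\begin{lem}\label{rec}
Suppose $G^n\to\cE$ along some sequence.

(a) Each $f\in\cD$ has a recovery sequence that vanishes wherever $f$ does.

(b) If $(u_n)$ is a recovery sequence for $f$, and $v_n\to v$ with $\cE^n(v_n)$ bounded, then $v\in\cD$ and $\Gamma^n(u_n,v_n)\to\Gamma(f,v)$ weakly.
\end{lem}
\begin{proof}
We have $\cE^n(v_n)\geq t^{-1}\langle v_n-P^n_tv_n,v_n\rangle$. Letting $n\to\infty$ and then $t\to0$ gives
\begin{equation}\label{lsc}
\liminf\cE^n(v_n)\geq\cE(v)\qquad\text{whenever }v_n\to v.
\end{equation}
For fixed $t$, $P^n_tf-P_tf\to0$ uniformly on $V^n$. Also $\cE^n(P^n_tf)\to\cE(P_tf)\leq\cE(f)$, since the convex functions $t\mapsto\langle P^n_{2t}f,f\rangle$ converge, and hence so do their derivatives. If $t_n\to0$ slowly enough, then $\tilde u_n:=P^n_{t_n}f$ satisfies $s_n:=\sup_{V^n}|\tilde u_n-f|\to0$ and $\limsup\cE^n(\tilde u_n)\leq\cE(f)$. The contractions $u_n:=\mathrm{sgn}(\tilde u_n)(|\tilde u_n|-s_n)_+$ prove (a).

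For (b), apply (\ref{lsc}) to $u_n+sv_n$, cancel $\cE(f)$, divide by $|s|$ and let $s\to0$ from either side. This shows that
\begin{equation}\label{pair}
\cE^n(u_n,v_n)\to\cE(f,v).
\end{equation}
In particular, sums of recovery sequences are recovery sequences. Let $(\chi_n)$ be a recovery sequence for $\chi\in\cD$. When $v_n=u_n$, each term on the right of (\ref{em}) has a recovery sequence as one argument, and so converges by (\ref{pair}). As $\cD$ is dense in $C_c(F)$, we get $\Gamma^n(u_n)\to\Gamma(f)$. By polarisation, $\Gamma^n(u_n,\chi_n)\to\Gamma(f,\chi)$. The Leibniz rule now gives
\[\cE^n(\chi_nu_n)=\int\chi^2d\Gamma^n(u_n)+2\int\chi f\,d\Gamma^n(u_n,\chi_n)+\int f^2d\Gamma^n(\chi_n)+o(1)\to\cE(\chi f),\]
so $(\chi_nu_n)$ is a recovery sequence. Hence (\ref{pair}) applies to all three terms in (\ref{em}) for general $v_n$, which proves (b).
\end{proof}

\begin{lem}\label{min}
Fix $\lambda,\varphi$, and let $f$ be the minimiser for $Q^n(\lambda,\varphi)$, or for $Q_\cE(\lambda,\varphi)$ with $\cE\in\fE$. Let $A$ be the corresponding operator. With constants depending on $\lambda$ and $\varphi$, the energy of $f$ is at most $C$, and
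\[|f(x)|+|Af(x)|\leq Ce^{-cd(o,x)},\qquad |f(x)-f(y)|\leq Cd(x,y)^\eta.\]
In the second case, $\Gamma(f)(B(x,r))\leq Cr^\eta$ for all $x$ and $r$.
\end{lem}
\begin{proof}
We have $f=\lambda\int_0^\infty e^{-\lambda t}P_t\varphi\,dt$ and $Af=\lambda(\varphi-f)$. The energy is at most $\lambda\|\varphi\|_2^2$, and the H\"older bound follows from (\ref{hol}). By (\ref{exit}), the mean of $e^{-\lambda\tau_{B(x,1)}}$ from $x$ is at most $1-c$, and iterating this gives the exponential decay. Finally, let $s,s'$ be the infimum and supremum of $f$ on $B(x,r)$, and put $h:=(f\vee s)\wedge s'-(0\vee s)\wedge s'$. Then
\[\Gamma(f)(B(x,r))\leq\cE(h)\leq\cE(f,h)\leq\|Af\|_1(s'-s)\leq Cr^\eta.\qedhere\]
\end{proof}

These minimisers, with $\lambda=1$, are dense in $\cF$. It follows that energy measures have no atoms.

Call $\cE\in\fE$ \emph{invariant} if $\cE(f\circ\psi)=\cE(f)$ for every admissible chart $\psi$ and every $f\in\cD$ supported in its image. Here $f\circ\psi$ is extended by zero. By (\ref{em}), $\Gamma(f\circ\psi)$ is then the pull-back of $\Gamma(f)$.

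\begin{propn}\label{det}
There exist a deterministic sequence $n_i\to\infty$ and a deterministic invariant form $\cE\in\fE$ such that $G^{n_i}\to\cE$, $\PP$-a.s.
\end{propn}
\begin{proof}
Choose $(n_i)$ so that the vectors $(Q^{n_i}(1,\varphi))_{\varphi\in\mathcal S}$ converge in distribution. By Skorokhod's theorem, we can couple the weights for different $i$ so that they converge almost surely. By Lemma \ref{cpt}, in this coupling $G^{n_i}\to\cE$ almost surely, where $\cE$ is a random element of $\fE$.

Define $\tilde Q^n(\lambda,f)$ in the same way as $Q^n(\lambda,f)$, but minimising only over functions that vanish off the support of $f$. It depends only on the edges that meet this support. For $f\in\cD$, Lemma \ref{rec}(a) gives
\begin{equation}\label{sand}
Q_\cE(\lambda,f)\leq\liminf_i\tilde Q^{n_i}(\lambda,f)\leq\limsup_i\tilde Q^{n_i}(\lambda,f)\leq\cE(f).
\end{equation}
Consequently $\lim_{\lambda\to\infty}\limsup_i\EE|\tilde Q^{n_i}(\lambda,f)-\cE(f)|=0$. Since $m(r)\to0$, the bounded random variables $\cE(f)$ and $\cE(f')$ are uncorrelated whenever $f,f'\in\cD$ have disjoint supports.

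Fix $f\in\cD$ and consider the random measure $\gamma:=\Gamma(f)$. By locality, (\ref{em}) and polarisation, for $\chi\in\cD$ the integral $\int\chi\,d\gamma$ is a linear combination of energies of deterministic functions supported in any given neighbourhood of the support of $\chi$. So the signed measure $\EE(\gamma\otimes\gamma)-\EE\gamma\otimes\EE\gamma$ vanishes off the diagonal of $F^2$. It also vanishes on the diagonal, because $\gamma$ is dominated by a deterministic measure without atoms. Its total mass, which is the variance of $\cE(f)$, is therefore zero. As $\cF$ is separable, $\cE$ is deterministic.

If $\psi$ is admissible and $f\in\cD$ is supported in its image, then $\tilde Q^n(\lambda,f\circ\psi)$ and $\tilde Q^n(\lambda,f)$ have the same law for large $n$. Using $Q^n\leq\tilde Q^n$ and (\ref{sand}), we find $Q_\cE(\lambda,f\circ\psi)\leq\cE(f)$. So $f\circ\psi\in\cD$ and $\cE(f\circ\psi)\leq\cE(f)$. The same argument for $\psi^{-1}$ gives equality.

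Since the limit is deterministic, the vectors above converge in probability on the original space. Passing to a subsequence and applying Lemma \ref{cpt} completes the proof.
\end{proof}

From now on, $(n_i)$ and $\cE$ are those of this proposition, and $\Gamma$ is the energy measure of $\cE$. The conjugate of an admissible chart by $\delta^{\pm1}$ is admissible, so all the forms $\sigma^k\cE$, $k\in\mathbb Z$, are invariant.

\section{Invariant energy forms}\label{inv}

We begin by covering $F$ with copies of finitely many balls. Take a maximal $\frac12$-separated subset of $F$, and a finite set $Y$ such that every point of $K$ is at distance less than $\frac12$ from $Y$. Move each point of the first set by less than $\frac12$, so that its admissible chart sends it into $Y$. We obtain a family $W$ of points such that the balls $B(w,1)$ cover $F$ and the balls $B(w,9)$ have bounded overlap, together with admissible charts
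\[\psi_w:B(w,9)\to B(y_w,9),\qquad y_w\in Y,\quad n(\psi_w)\leq n_0.\]
Given a form in $\fE$ with energy measure $\Gamma'$ and operator $A'$, and $f$ in the domain of $A'$, write
\[e_w:=\Gamma'(f)(B(w,9)),\qquad b_w:=\sup_{B(w,9)}|A'f|^2.\]
The next lemma is a substitute for first-order Taylor expansion. Finitely many functions play the role of the affine ones.

\begin{lem}\label{taylor}
For each $\eps\in(0,1)$ there is an integer $D(\eps)$ with the following property. Let $\cE'\in\fE$ be invariant. For each $y\in Y$ there is a set $\cN_y\subset\cD$ of at most $D(\eps)$ functions, supported in $B(y,4)$ and satisfying $\cE'(g)+\|g\|_\infty^2\leq C$, such that if $f$ is a continuous function in the domain of $A'$ with $A'f$ bounded, and $w\in W$, then there exist $g_w\in\cN_{y_w}$, $a_w\geq0$ and $c_w\in\mathbb R$ for which $T_w:=a_w\,g_w\circ\psi_w$ satisfies
\begin{gather*}
a_w^2\leq C(e_w+b_w),\\
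r_w:=\Gamma'(f-T_w)(B(w,3))+\sup_{B(w,3)}|f-c_w-T_w|^2\leq C(\eps^2e_w+b_w).
\end{gather*}
The constant $C$ does not depend on $\cE'$ or $f$.
\end{lem}
\begin{proof}
Fix $\xi_y\in\cD$ equal to one on $B(y,3)$ and supported in $B(y,4)$. If $k$ is continuous and $\cE'$-harmonic in $B(y,5)$, then
\begin{equation}\label{cacc}
\cE'(\xi_yk)=\cE'(k,\xi_y^2k)+\int k^2d\Gamma'(\xi_y)=\int k^2d\Gamma'(\xi_y)\leq C\sup_{B(y,4)}k^2.
\end{equation}
Let $\mathcal H_y$ be the set of such $k$ with $k(y)=0$ and $|k(x)-k(z)|^2\leq C_*d(x,z)^{2\eta}$, where $C_*$ is the constant in (\ref{reg}). By the Arzel\`a--Ascoli theorem, $\mathcal H_y$ contains an $\eps$-net for the uniform norm whose size is bounded independently of $\cE'$. Let $\cN_y$ consist of the products of $\xi_y$ with the members of this net.

Write $f=h+v$, where $v$ is the Green potential of $A'f$ in $B(w,9)$, so that $h$ is harmonic in this ball. The bound on mean exit times gives $\|v\|_\infty^2\leq Cb_w$, and then $\cE'(v)=\langle A'f,v\rangle\leq Cb_w$. Put $c_w:=h(w)$ and $a_w^2:=\Gamma'(h)(B(w,9))\leq C(e_w+b_w)$. By (\ref{reg}) and invariance, $h=c_w+a_w\,k\circ\psi_w$ on $B(w,5)$ for some $k\in\mathcal H_{y_w}$. Choose $k'$ in the net within $\eps$ of $k$, and let $g_w:=\xi_{y_w}k'$. On $B(w,3)$,
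\[f-c_w-T_w=v+a_w\big(\xi_{y_w}(k-k')\big)\circ\psi_w,\]
and (\ref{cacc}) gives $r_w\leq C(b_w+\eps^2a_w^2)$.
\end{proof}

We will apply this to slowly varying functions. Fix $\lambda,\varphi$, and for $j\geq0$ set $\lambda_j:=L^{-\beta j}\lambda$ and $\varphi_j:=\varphi\circ\delta^{-j}$. A change of variables gives
\begin{equation}\label{Qscale}
Q^{n+j}(\lambda,\varphi)=\rho^jQ^n(\lambda_j,\varphi_j),\qquad Q_{\sigma^j\cE'}(\lambda,\varphi)=\rho^jQ_{\cE'}(\lambda_j,\varphi_j).
\end{equation}
If $f$ is the minimiser on the right, then $f\circ\delta^j$ is the minimiser on the left. By Lemma \ref{min}, the energy of $f$ is at most $C\rho^{-j}$, and $|A'f(x)|\leq CL^{-\beta j}\exp(-cL^{-j}d(o,x))$. Hence
\begin{equation}\label{sums}
\rho^j\sum_we_w\leq C,\qquad\rho^j\sum_wb_w\leq C\rho^jL^{\alpha j-2\beta j}=CL^{-\beta j},
\end{equation}
where $C$ depends on $\lambda$ and $\varphi$. The same bounds hold on $G^n$.

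Now let $\cC$ be the vector space of symmetric bilinear maps $\Xi$ from $\cF\times\cF$ to the finite signed measures on $F$ such that:
\begin{itemize}
\item there is a constant $M$ with $|\Xi(f)|\leq M\Gamma(f)$ for all $f\in\cF$;
\item $\Xi(f\circ\psi)$ is the pull-back of $\Xi(f)$, for every admissible chart $\psi$ and every $f\in\cD$ supported in its image.
\end{itemize}
The least such $M$ defines a norm $\|\Xi\|$. By polarisation, $|\Xi(f,g)|(S)^2\leq\|\Xi\|^2\,\Gamma(f)(S)\,\Gamma(g)(S)$ for Borel sets $S$. We have $\Gamma\in\cC$, and rescaling acts on $\cC$ by $(\sigma\Xi)(f)(S):=\rho\,\Xi(f\circ\delta^{-1})(\delta S)$. Since $\sigma^k\Gamma$ is the energy measure of $\sigma^k\cE\in\fE$,
\begin{equation}\label{power}
|(\sigma^k\Xi)(f)|\leq\|\Xi\|\,(\sigma^k\Gamma)(f)\leq C\|\Xi\|\,\Gamma(f),\qquad k\in\mathbb Z.
\end{equation}

\begin{propn}\label{fd}
The space $\cC$ is finite-dimensional, and $\sigma$ generates a relatively compact subgroup of $GL(\cC)$.
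\end{propn}
\begin{proof}
By (\ref{power}), only the first claim needs proof. Let $\eps\in(0,1)$. Take a partition of unity $(\theta_w)_{w\in W}$ by uniformly Lipschitz functions, with $\theta_w$ supported in $B(w,2)$. Let $\mathcal P$ be a finite $\eps$-net, in the uniform norm, for the functions $\theta_w\circ\psi_w^{-1}$. Let $\cN^j$ be the union of the sets $\cN_y$ given by Lemma \ref{taylor} for $\cE'=\sigma^{-j}\cE$. The number of linear conditions
\begin{equation}\label{tests}
\int\pi\,d(\sigma^{-j}\Xi)(g)=0,\qquad\pi\in\mathcal P,\ g\in\cN^j,
\end{equation}
is bounded by some $D'$ that does not depend on $j$. Suppose $\cC$ has a subspace of dimension $D'+1$. For each $j$, this subspace contains a unit vector $\Xi_j$ satisfying (\ref{tests}). Along a subsequence, $\Xi_j$ converges to a unit vector $\Xi$. We will show that $\|\Xi\|\leq C_0\eps$ with $C_0$ independent of $\eps$, which is a contradiction when $\eps$ is small.

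Let $f_0$ be the minimiser for $Q_\cE(1,\varphi)$, where $\varphi\in C_c(F)$. Then $f:=f_0\circ\delta^{-j}$ is the minimiser for $Q_{\cE'}(L^{-\beta j},\varphi_j)$. Apply Lemma \ref{taylor} to $f$, and write $\Xi':=\sigma^{-j}\Xi_j$, so that $|\Xi'(\cdot)|\leq\Gamma'(\cdot)$. By invariance and (\ref{tests}),
\[\Big|\int\theta_w\,d\Xi'(T_w)\Big|=a_w^2\Big|\int\theta_w\circ\psi_w^{-1}\,d\Xi'(g_w)\Big|\leq C\eps a_w^2.\]
Replacing $T_w$ by $f$ changes the integral by at most $r_w+2\sqrt{r_we_w}$. Therefore
\[\Big|\int\theta_w\,d\Xi'(f)\Big|\leq C(\eps e_w+\eps^{-1}b_w),\]
with $C$ independent of $\varphi$. Let $\chi\in C_c(F)$, multiply by $\rho^j|\chi(\delta^{-j}w)|$ and sum over $w$. Under $\delta^{-j}$, the measures $\rho^j\Xi'(f)$ and $\rho^j\Gamma'(f)$ are carried to $\Xi_j(f_0)$ and $\Gamma(f_0)$. The functions $\sum_w\chi(\delta^{-j}w)\,\theta_w\circ\delta^j$ converge uniformly to $\chi$, and the terms involving $b_w$ vanish in the limit by (\ref{sums}). Using the bounded overlap of the balls $B(w,9)$, we obtain
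\[\Big|\int\chi\,d\Xi(f_0)\Big|\leq C_0\eps\int|\chi|\,d\Gamma(f_0).\]
The functions $f_0$ are dense in $\cF$, so $\|\Xi\|\leq C_0\eps$.
\end{proof}

To go further in low dimensions, we use the bound on martingale dimension proved by Chen and Murugan \cite{CM}, which extends a theorem of Hino \cite{Hino}. For a regular, strongly local Dirichlet form on a space with volume growth $r^\alpha$, satisfying the Poincar\'e inequality and the capacity upper bound with exponent $\beta$, it states the following. For any $f_1,\dots,f_k\in\cF$, the matrix of densities of the measures $\Gamma(f_a,f_b)$ with respect to $\sum_a\Gamma(f_a)$ has rank at most $2\alpha/\beta$ almost everywhere.

\begin{propn}\label{per}
If $\alpha<\beta$, then some positive power of $\sigma$ is the identity on $\cC$.
\end{propn}
\begin{proof}
Order $\cC$ by declaring $\Xi\geq0$ when all the measures $\Xi(f)$ are non-negative. Let $\Xi\in\cC$ and $f_1,f_2\in\cF$. Almost everywhere, the density matrix of $\Gamma(f_a,f_b)$ has rank at most one, and a multiple of it dominates, as a quadratic form, plus and minus the density matrix of $\Xi(f_a,f_b)$. The second matrix is therefore a scalar multiple of the first. So there is a bounded Borel function $\kappa$ such that $\Xi(f)=\kappa\Gamma(f)$, and hence $|\Xi(f)|=|\kappa|\Gamma(f)$, for all $f$ in the span of $f_1,f_2$. It follows that the continuous map $f\mapsto|\Xi(f)|$ satisfies the parallelogram law. It thus defines an element of $\cC$, which is the least upper bound of $\Xi$ and $-\Xi$.

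We have shown that $\cC$ is a finite-dimensional vector lattice with a closed positive cone. Such a lattice is isomorphic to $\mathbb R^q$ with the coordinate order. As $\sigma$ is an order automorphism, it permutes the coordinate rays, and some power $\sigma^\ell$ is diagonal with positive entries. By (\ref{power}), these entries equal one.
\end{proof}

\section{Proof of the local limit theorems}\label{proof}

We need test functions that are controlled on both $F$ and $G^n$. For $v\in\cD$, set
\[\|v\|_\eta:=\|v\|_\infty+\sup_{0<d(x,y)\leq1}\frac{|v(x)-v(y)|}{d(x,y)^\eta},\qquad
\|v\|_{(n)}:=\|v\|_\eta+\cE(v)^{1/2}+\cE^n_*(v)^{1/2},\]
where $\cE^n_*$ is the form $\cE^n$ with unit weights.

For fixed $r<r'$, there are functions with values in $[0,1]$, equal to one on $B(x,r)$ and supported in $B(x,r')$, whose H\"older norms and energies are bounded uniformly in $x$. This is true both for $\cE$ and, uniformly in $n$, for $G^n$. Indeed, it suffices to truncate $P_t\mathbf 1_{B(x,(r+r')/2)}$ for a small fixed $t$, using (\ref{exit}), (\ref{hol}) and $\cE(P_tf)\leq\|f\|_2^2/t$. Since $V$ is uniformly separated and coarsely dense, products and quotients of these functions give a partition of unity $(\zeta_x)_{x\in V}$ in $\cD$ with $\zeta_x(x)=1$, and with uniformly bounded energies, H\"older norms and support diameters.

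We extend a function $v$ on $V^n$ to $F$ as $\sum_{x\in V}v(\delta^{-n}x)\,\zeta_x\circ\delta^n$, and keep the same name for it. The extension preserves constants, and $\cE(\zeta_x\circ\delta^n)\leq C\rho^n$. Hence
\begin{equation}\label{ext}
\Gamma(v)(B(x,r))\leq C\,\Gamma^n(v)(B(x,r+CL^{-n})),
\end{equation}
and the H\"older seminorm of the extension on $B(x,r)$ is bounded in the same way by that of $v$ on the larger ball. By extending the discrete cut-off functions, we obtain for each $n$ a deterministic partition of unity $(\theta_w)_{w\in W}$, with $\theta_w$ supported in $B(w,2)$, and functions $\chi_w$ equal to one on $B(w,3)$ and supported in $B(w,4)$, such that
\[\|\theta_w\|_{(n)}+\|\chi_w\|_{(n)}\leq C.\]

We next measure how well $G^n$ imitates a given function. For $z\in F$ and a signed measure $\gamma$, let $[\gamma]_z$ be the supremum of $|\int\chi\,d\gamma|$ over $\chi$ supported in $B(z,4)$ with $\|\chi\|_\eta\leq1$. For $g\in\cD$ supported in $B(z,4)$, define
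\begin{equation}\label{defect}
\Delta^n(g,z):=\inf_u\Big\{\sup_{V^n}|u-g|^2+[\Gamma^n(u)-\Gamma(g)]_z+\sup_v\,[\Gamma^n(u,v)-\Gamma(g,v)]_z^2\Big\}.
\end{equation}
Here $u$ ranges over functions on $V^n$ supported in $B(z,4)$, and $v$ over elements of $\cD$ supported in $B(z,4)$ with $\|v\|_{(n)}\leq1$.

\begin{lem}\label{deflem}
Let $g\in\cD$ be supported in $B(y,4)$, where $y\in Y$.

(a) We have $\Delta^n(g,y)\leq\|g\|_\infty^2+2\cE(g)$, and $\EE\Delta^{n_i}(g,y)\to0$ as $i\to\infty$.

(b) If $y_w=y$, then $\Delta^n(g\circ\psi_w,w)$ has the same law as $\Delta^n(g,y)$, and depends only on the weights of $G^n$ in $B(w,5)$.
\end{lem}
\begin{proof}
The bound in (a) follows on taking $u=0$. Fix weights for which $G^{n_i}\to\cE$, and take for $u$ the recovery sequence $(u_n)$ of Lemma \ref{rec}(a). For measures with bounded total variation and supports in a fixed compact set, weak convergence implies convergence in $[\,\cdot\,]_y$. So the first two terms in (\ref{defect}) tend to zero. Any sequence $(v_n)$ of test functions has a subsequence that converges to some $v$, uniformly and weakly in $\cF$. Along it, $\Gamma(g,v_n)\to\Gamma(g,v)$ weakly, and $\Gamma^n(u_n,v_n)$ has the same limit by Lemma \ref{rec}(b). Thus the third term also tends to zero, and (a) follows by bounded convergence.

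For (b), note that composition with $\psi_w$ preserves $\|\cdot\|_\eta$, $\|\cdot\|_{(n)}$ and energy measures for functions supported in $B(y,4)$, and that $\psi_w$ preserves the law of the weights.
\end{proof}

The following proposition is the central estimate. It says that the error made at level $n_i$ does not accumulate over the subsequent levels.

\begin{propn}\label{shadow}
For every $\lambda>0$ and $\varphi\in C_c(F)$, $\PP$-a.s.,
\[\lim_{i\to\infty}\limsup_{j\to\infty}\big|Q^{n_i+j}(\lambda,\varphi)-Q_{\sigma^j\cE}(\lambda,\varphi)\big|=0.\]
\end{propn}
\begin{proof}
Fix $\eps\in(0,1)$, and let $\cN_y$ be the sets given by Lemma \ref{taylor} for $\cE$. Let $n=n_i$, where $i$ is any index large enough that $\EE\Delta^n(g,y)\leq\eps^2$ for all $y\in Y$ and $g\in\cN_y$. It is enough to show that the upper limit in $j$ is almost surely at most $C\eps$.

Let $f$ be the minimiser for $Q_\cE(\lambda_j,\varphi_j)$, and apply Lemma \ref{taylor} to it. The resulting $a_w,c_w,g_w,r_w$ depend on $j$, but are deterministic. Put
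\[\Delta_w:=\Delta^n(g_w\circ\psi_w,w),\qquad z_w:=r_w+a_w^2(\Delta_w+\eps^2),\qquad Z_j:=\rho^j\sum_wz_w.\]
By (\ref{sums}) and Lemma \ref{deflem}, $Z_j\leq C$ and $\EE Z_j\leq C(\eps^2+L^{-\beta j})$. The coefficients $\rho^ja_w^2$ have bounded sum. By the last assertion of Lemma \ref{min}, applied to $f\circ\delta^j$, their sum over any ball of radius $L^{j/2}$ is at most $CL^{-\eta j/2}$. Splitting pairs of points of $W$ at this distance, we get
\[\mathrm{Var}(Z_j)\leq C\big(L^{-\eta j/2}+m(cL^{j/2})\big),\]
which is summable. Hence, almost surely,
\begin{equation}\label{Z}
\limsup_{j\to\infty}Z_j\leq C\eps^2.
\end{equation}

The rest of the proof is deterministic. Fix weights for which (\ref{Z}) holds and $\nu^{n+j}\to\nu$. Choose $u_w$ attaining the infimum that defines $\Delta_w$ to within $\eps^2$, and let $U_w:=c_w+a_wu_w$. Then
\begin{equation}\label{close}
\sup_{V^n\cap B(w,3)}|U_w-f|^2\leq2z_w.
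\end{equation}
Also, $\int\theta_w\,d\Gamma^n(U_w)$ differs from $\int\theta_w\,d\Gamma(T_w)$ by at most $Cz_w$, and the latter differs from $\int\theta_w\,d\Gamma(f)$ by at most $r_w+2\sqrt{r_we_w}$. Summing over $w$ gives
\begin{equation}\label{quad}
\rho^j\sum_w\int\theta_w\,d\Gamma^n(U_w)\leq\rho^j\cE(f)+C\sqrt{Z_j}.
\end{equation}

\emph{Upper bound.} Let $U:=\sum_w\theta_wU_w$. For an oriented edge, write $\nabla h$ for the increment of a function $h$ and $\bar h$ for the average of its two values. Since $\sum_w\nabla\theta_w=0$,
\[\nabla U=\sum_w\bar\theta_w\nabla U_w+\sum_w(\bar U_w-\bar f)\nabla\theta_w.\]
Consider the $\ell^2$ norm on edges with weights $\rho^n\mu_{xy}$. By convexity, the squared norm of the first sum is at most $\sum_w\int\theta_w\,d\Gamma^n(U_w)$. By bounded overlap and (\ref{close}), that of the second is at most $C\sum_wz_w\cE^n(\theta_w)\leq C\sum_wz_w$. Hence (\ref{quad}) yields
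\[\rho^j\cE^n(U)\leq\rho^j\cE(f)+C\sqrt{Z_j}.\]
Moreover, by (\ref{close}),
\[\rho^j\lambda_j\|U-f\|^2_{L^2(\nu^n)}\leq CL^{-\beta j}Z_j.\]
By Lemma \ref{min}, the functions $f\circ\delta^j$ are equicontinuous and decay exponentially, uniformly in $j$. Since $\nu^{n+j}\to\nu$, it follows that
\begin{equation}\label{mass}
\rho^j\lambda_j\big(\|f-\varphi_j\|^2_{L^2(\nu^n)}-\|f-\varphi_j\|^2_{L^2(\nu)}\big)=\int(f\circ\delta^j-\varphi)^2\,d(\nu^{n+j}-\nu)\to0.
\end{equation}
Using $U$ as a competitor in (\ref{Qscale}), we conclude that
\[Q^{n+j}(\lambda,\varphi)\leq Q_{\sigma^j\cE}(\lambda,\varphi)+C\sqrt{Z_j}+o(1).\]

\emph{Lower bound.} Let $v$ be the minimiser for $Q^n(\lambda_j,\varphi_j)$, extended to $F$. It decays exponentially, and so belongs to $\cF$. Put
\[e'_w:=\Gamma^n(v)(B(w,9))+\sup_{V^n\cap B(w,9)}|A^nv|^2.\]
By the discrete version of (\ref{sums}), $\rho^j\sum_we'_w\leq C$. By (\ref{reg}), (\ref{ext}) and the Leibniz rule, the function $v_w:=\chi_w(v-v(w))$ satisfies $\|v_w\|_{(n)}^2\leq Ce'_w$. It differs from $v$ by a constant on $B(w,3)$. The third term in (\ref{defect}) therefore gives
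\[\Big|\int\theta_w\,d\Gamma^n(U_w,v)-\int\theta_w\,d\Gamma(T_w,v)\Big|\leq C\sqrt{z_we'_w}.\]
By (\ref{ext}), replacing $T_w$ by $f$ costs at most $C\sqrt{r_we'_w}$. Summing over $w$ and applying the Cauchy--Schwarz inequality,
\begin{equation}\label{bil}
\rho^j\Big|\sum_w\int\theta_w\,d\Gamma^n(U_w,v)-\cE(f,v)\Big|\leq C\sqrt{Z_j}.
\end{equation}
Now $\Gamma^n(v)\geq2\Gamma^n(U_w,v)-\Gamma^n(U_w)$ for each $w$. Integrate against $\theta_w$, sum, and use (\ref{quad}) and (\ref{bil}), to get
\[\rho^j\cE^n(v)\geq\rho^j\big(2\cE(f,v)-\cE(f)\big)-C\sqrt{Z_j}.\]
By Lemma \ref{min}, (\ref{mass}) also holds with $v$ in place of $f$. Thus
\[Q^{n+j}(\lambda,\varphi)\geq\rho^j\big(2\cE(f,v)-\cE(f)+\lambda_j\|v-\varphi_j\|^2_{L^2(\nu)}\big)-C\sqrt{Z_j}-o(1).\]
The expression in brackets is a convex function of $v\in\cF$. By the Euler--Lagrange equation for $f$, it is minimised at $v=f$, where it equals $Q_\cE(\lambda_j,\varphi_j)$. Hence
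\[Q^{n+j}(\lambda,\varphi)\geq Q_{\sigma^j\cE}(\lambda,\varphi)-C\sqrt{Z_j}-o(1).\]
The two bounds and (\ref{Z}) complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{fd}, we may pass to a subsequence along which $\sigma^{-n_i}\Gamma$ converges in norm to some $\bar\Gamma\in\cC$. Define $\bar\cE(f):=\bar\Gamma(f)(F)$. Since the forms $\sigma^{-n_i}\cE$ are uniformly comparable to $\cE$, there are numbers $s_i\to0$ with
\begin{equation}\label{ratio}
(1-s_i)\bar\cE\leq\sigma^{-n_i}\cE\leq(1+s_i)\bar\cE.
\end{equation}
In particular, $Q_{\sigma^{-n_i}\cE}\to Q_{\bar\cE}$, and so $\bar\cE\in\fE$ by Lemma \ref{cpt}(b). Let $\bar X$ be its diffusion and $\bar p$ its heat kernel.

Applying $\sigma^n$ to (\ref{ratio}) shows that
\[|Q_{\sigma^{n-n_i}\cE}(1,\varphi)-Q_{\sigma^n\bar\cE}(1,\varphi)|\leq s_i\|\varphi\|^2_{L^2(\nu)}\]
for every $n$. Combining this with Proposition \ref{shadow}, with $j=n-n_i$, and letting $i\to\infty$, we find that, $\PP$-a.s.,
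\[\lim_{n\to\infty}\big(Q^n(1,\varphi)-Q_{\sigma^n\bar\cE}(1,\varphi)\big)=0,\qquad\forall\varphi\in\mathcal S.\]
By Lemma \ref{cpt}, every sequence of levels has a subsequence along which both $G^n$ and $\sigma^n\bar\cE$ converge, and the last display forces the two limits to agree. Consequently, $\PP$-a.s.,
\begin{equation}\label{llt}
p^n_t(x,y)-L^{\alpha n}\bar p_{L^{\beta n}t}(\delta^nx,\delta^ny)\to0
\end{equation}
along the full sequence, uniformly for $t$ in compact subsets of $(0,\infty)$ and $x,y\in V^n$ in bounded sets. By (\ref{exit}) and the on-diagonal upper bound, both terms are uniformly small when $d(x,y)$ is large, so the restriction on $y$ can be dropped. Every large time has the form $L^{\beta n}t$ with $t\in[1,L^\beta)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scal}]
We have $(\sigma^n\bar\cE)(f)=(\sigma^n\bar\Gamma)(f)(F)$ with $\bar\Gamma\in\cC$. So the assertions about $\sigma$ follow from Propositions \ref{fd} and \ref{per}. If $\sigma^{n_k}\bar\cE\to\cE'$, then, as above, $\cE'\in\fE$ and the heat kernels converge. By (\ref{llt}), $G^{n_k}\to\cE'$. Together with (\ref{exit}), this gives convergence of the finite-dimensional distributions. Tightness in $D(\mathbb R_+,F)$ follows from (\ref{exit}) and Aldous's criterion.
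\end{proof}

\section{Tightness and the parabolic Harnack inequality}\label{conv}

In this section the weights are equal to one, and only Assumption \ref{geom} is in force, again with $r_0=10$. For large $n$, the charts identify the walk on $G^n$ started from $x$ and killed on leaving $B(x,r)$, $r\leq9$, with a walk of the same kind started in $K$. This turns qualitative information near $o$ into estimates at all locations and scales.

\begin{proof}[Proof of Theorem \ref{tight}]
That Assumption \ref{hk} implies (\ref{T1}) and (\ref{T2}) follows from (\ref{HK}), (\ref{exit}) and (\ref{hol}). Suppose conversely that (\ref{T1}) and (\ref{T2}) hold. By the remark above, (\ref{T1}) holds uniformly over $x\in V^n$. In terms of $\cG$, for every $\eps>0$ there is therefore a constant $a$ such that
\begin{equation}\label{E}
\mathbf P_x(\tau_{B(x,at^{1/\beta})}\leq t)\leq\eps,\qquad\forall x\in V,\ t\geq1.
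\end{equation}
(For bounded $t$, this is a bound on a Poisson number of jumps.) Let $M(t):=\sup_{x,y}p_t(x,y)=\sup_xp_t(x,x)\leq1$. Put $B:=B(x,(a+1)t^{1/\beta})$, and let $p^B$ be the density of the walk killed on leaving $B$. A path that leaves $B$ by time $t$ is outside it during $[0,t/2]$ or during $[t/2,t]$. So reversibility and (\ref{E}) give
\begin{equation}\label{kill}
0\leq p_t(x,y)-p^B_t(x,y)\leq2\eps M(t/2),\qquad y\in B(x,t^{1/\beta}).
\end{equation}

Choose $t_0$ with $(a+1)Lt_0^{1/\beta}\leq9$, and write each large $t$ as $L^{\beta n}t'$, with $t'\in I:=[t_0,L^\beta t_0]$. Since the densities integrate to one, (\ref{T2}) and Assumption \ref{geom}(b) imply that $p^n_{t'}(x',x')$ is bounded for $x'\in V^n\cap K$, $t'\in I$ and large $n$. The charts then give $p^B_t(x,x)\leq C_\eps t^{-\alpha/\beta}$ for all $x$. By (\ref{kill}),
\[M(t)\leq C_\eps t^{-\alpha/\beta}+2\eps M(t/2),\qquad t\geq1.\]
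Taking $\eps=2^{-2-\alpha/\beta}$ and iterating, we get $M(t)\leq Ct^{-\alpha/\beta}$.

By (\ref{E}) and the Cauchy--Schwarz inequality, $p_t(x,x)\geq c_0t^{-\alpha/\beta}$ for $t\geq1$. Now choose $\eps$ so small that the right-hand side of (\ref{kill}) is at most $\frac14c_0t^{-\alpha/\beta}$, and redefine $a$, $t_0$ and $I$ accordingly. By (\ref{T2}), there is $s\in(0,t_0^{1/\beta})$ such that, for large $n$,
\[p^n_{t'}(x',y')\geq\tfrac12c_0(t')^{-\alpha/\beta},\qquad x'\in V^n\cap K,\ d(x',y')\leq s,\ t'\in I.\]
By (\ref{kill}), the killed density satisfies the same bound with $\frac14c_0$, and the charts carry this to every starting point. Thus $p_t(x,y)\geq ct^{-\alpha/\beta}$ whenever $d(x,y)\leq ct^{1/\beta}$ and $t$ is large. For bounded $t\geq1$ this is immediate.

The exit time bound (\ref{E}), the on-diagonal upper bound and the near-diagonal lower bound imply (\ref{HK}) by the usual chaining arguments (see \cite{Bar}, \cite{GT}).
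\end{proof}

\section{Examples}\label{ex}

In examples, the geometric assumptions are elementary to check. Assumption \ref{hk} is a real restriction, as the carpet-like set of \cite{CQ2} indicates. When $\alpha<\beta$, it is equivalent to the effective resistance being comparable to $d^{\beta-\alpha}$ (see \cite{BCK}).

\subsection{Carpets with arbitrary patterns}\label{digit}

Let $L\geq2$ be an integer. Let $D\subset\mathbb Z^k$ be a set of $N\geq2$ digits containing $0$, such that, for each $n$, the set $V_n$ of sums $\sum_{i=0}^{n-1}L^ia_i$, $a_i\in D$, has $N^n$ elements. Put
\[V:=\bigcup_nV_n,\qquad F:=V+\Big\{\sum_{i\geq1}L^{-i}a_i:\ a_i\in D\Big\},\qquad\delta x:=Lx.\]
Fix a finite set $S=-S\subset\mathbb Z^k\setminus\{0\}$, and define $\cG$ by joining $x,y\in V$ when $x-y\in S$. No symmetry is required of $D$.

\begin{propn}\label{cor}
Suppose that $d_\cG$ is comparable to the Euclidean distance, and that $\cG$ satisfies Assumption \ref{hk} with $\alpha=\ln N/\ln L$. Let the weights be the restriction to $\cG$ of a translation invariant field on the edges $\{x,x+s\}$, $x\in\mathbb Z^k$, $s\in S$, that satisfies Assumptions \ref{wts}(a) and \ref{wts}(c). Then the conclusions of Theorems \ref{main} and \ref{scal} hold.
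\end{propn}
\begin{proof}
Limits of rescaled shortest paths show that the intrinsic length metric $d$ of $F$ is comparable to the Euclidean one, which gives Assumption \ref{geom}(a). The set $V$ is the disjoint union of the blocks $L^nx+V_n$, $x\in V$, which gives (b). For fixed $R$, the pattern $(V-x)\cap[-R,R]^k$ takes finitely many values as $x$ ranges over $V$. Since $V^n=V+L^{-n}V_n$, this pattern determines $F-x$ and every $G^n-x$ within Euclidean distance $R-C$ of the origin. If $R$ is large, translations between points with the same pattern are therefore admissible charts on balls of a fixed radius. This gives Assumptions \ref{geom}(c) and \ref{wts}(b).

Let $s_n$ be the expected total weight of the edges within $V_n$. Then $Ns_n\leq s_{n+1}\leq CN^{n+1}$, so $N^{-n}s_n$ converges to some $s$. For distinct $x,x'\in V_l$, the edges between $L^nx+V_n$ and $L^nx'+V_n$ have expected total weight at most $s_{n+l}-N^ls_n=o(N^n)$. Hence, for each fixed $l$, the mass that $\EE\nu^n$ gives to any one rescaled block of level $n-l$ tends to $2sN^{-l}$. These blocks have diameter $O(L^{-l})$, and Assumption \ref{wts}(d) follows.
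\end{proof}

For generalised Sierpinski carpet graphs, Assumption \ref{hk} is proved in \cite{BBrw}. The proposition then gives a local limit theorem without subsequences in the setting of \cite{CH}, Section 7.5. It also allows laws that distinguish the coordinate directions, which are excluded by the invariance hypothesis of \cite{CC2}.

The unconstrained carpets of Cao and Qiu, in dimensions two \cite{CQ1} and three \cite{CQ3}, have cells that need not lie on a grid, so that neighbouring cells need not be reflections of one another. When the offsets are rational, these sets are of the above form after a change of scale, with $S$ a large enough box with its centre removed. Assumption \ref{hk} follows from the heat kernel estimates in those papers and their stability under rough isometries \cite{BBK}. In the planar case $\alpha<\beta$, so Theorem \ref{scal}(b) applies.

\subsection{Nested fractals and products}

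For the nested fractal graphs of \cite{CH}, Section 7.3, with uniformly bounded and cell independent weights, the metric, volume, heat kernel and measure assumptions are recorded there. Cells meet only at vertices, and boundedly many meet at each one. So there are finitely many local configurations of cells, and the cellwise similitudes between like configurations provide admissible charts. The weights have finite range of dependence, and hence Theorem \ref{main} applies. The second term in (\ref{llt}) is deterministic, so the local limit theorem proved in probability in \cite{CH} holds almost surely. Weaker conditions on the weights are treated in \cite{CJQ}, using finite ramification.

Assumptions \ref{geom} and \ref{hk} are also inherited by the Cartesian product of two graphs with the same $L$ and $\beta$, the volume exponents being added. Charts are formed coordinatewise, and the pair of independent walks is, up to a factor of two in time, the walk on the product graph with bounded weights. Theorem \ref{main} thus applies, for example, to independent, identically distributed, uniformly elliptic weights on the product of two Sierpinski gasket graphs, which is transient and infinitely ramified.

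\subsection{Periodic and quasi-periodic scaling}\label{sharp}

Take $F=\mathbb C$, the square lattice $\cG$ on $\mathbb Z[\mathrm i]$, and $\delta z=(2+\mathrm i)z$. Give horizontal edges weight one and vertical edges weight two. Translations by $\mathbb Z[\mathrm i]$ are admissible charts, and all our assumptions hold with $\alpha=\beta=2$. The homogenised form is $\int((\partial_1f)^2+2(\partial_2f)^2)$, and $\sigma$ rotates its axes through the angle $\arg(2+\mathrm i)$, which is an irrational multiple of $\pi$. So $(X^n)$ converges along no arithmetic progression, and Theorem \ref{scal}(b) does not extend to spectral dimension two.

Finally, take the Vicsek tree given by $L=3$, $D=\{0,\pm1,\pm\mathrm i\}$ and nearest-neighbour edges in Section \ref{digit}, with the same weights, but use the dilation $\delta z=3\mathrm iz$. Here $\alpha<\beta=\alpha+1$. Resistances on a tree add along paths, so the rescaled resistance from $0$ to $1$ alternates between $1$ and $\frac12$. Hence $\ell=1$ is not possible in Theorem \ref{scal}(b).

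\end{document}
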